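\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ev}{ev}

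\title{Gluing Abelian Schemes from Curves over Finite Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an $\ell$-adic local system on a smooth variety over a finite field comes from a family of abelian varieties if its restriction to a sufficiently general curve does. The rank and the ramification are arbitrary. This extends results of Krishnamoorthy and P\'al in rank two. The proof rests on an Arakelov inequality in characteristic $p$ that holds up to isogeny, and it does not use crystalline companions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\paragraph{Convention.}
Throughout, $k$ is a finite field of characteristic $p$ with $q$ elements, and $\ell\neq p$ is a prime. A local system is a lisse $\Ql$-sheaf. For an abelian scheme $f:A\to Y$ we put $H(A):=R^1f_*\Ql$.

This paper asks whether a family of abelian varieties can be recovered from its restrictions to curves. Over $\mathbb C$, Simpson showed that on a smooth projective variety the property of underlying a variation of Hodge structure can be tested on an ample curve~\cite{Sim}. Over $k$, Drinfeld showed how to glue local systems from curves, and asked whether local systems in higher dimension are of geometric origin~\cite{Dri}. Krishnamoorthy and P\'al passed from curves to higher dimension for abelian schemes in two situations, both of rank two. The first concerns abelian schemes of $\mathrm{GL}_2$-type on projective varieties~\cite{KP1}. The second concerns rank two local systems with infinite monodromy at infinity~\cite{KP2}. We treat the general case.

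\begin{defn}
A local system $L$ on a normal variety $X$ is \emph{of abelian origin} if there exist a dense open subset $U\subset X$ and an abelian scheme $A$ over $U$ such that the semisimplification of $L|_U$ is a direct summand of $H(A)$.
\end{defn}

\begin{defn}\label{sections}
Let $X$ be a smooth geometrically connected variety of dimension $n\geq2$, and let $\phi:X\to\PP^N$ be an unramified morphism, for example an immersion. Let $S$ be the Grassmannian of linear subspaces $\Lambda_s\subset\PP^N$ of codimension $n-1$. The \emph{curve sections} of $X$ are the schemes $C_s:=\phi^{-1}(\Lambda_s)$ over $k(s)$. They form a family $\pi:\cC\to S$ with an evaluation map $\ev:\cC\to X$.
\end{defn}

\begin{thm}[Main theorem]\label{main}
Let $X$ and $S$ be as in Definition~\ref{sections}, and let $L$ be a local system on $X$. Suppose that, for a Zariski dense set of closed points $s\in S$, the section $C_s$ is a smooth connected curve and $L|_{C_s}$ is of abelian origin. Then $L$ is of abelian origin.
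\end{thm}

Equivalently, there is a dense open subset of $S$, depending on $L$, such that any single closed point of it detects whether $L$ is of abelian origin. The theorem has the following consequences.

\begin{cor}\label{glue}
Let $L$ be a semisimple local system on a smooth variety $X$ over $k$. Suppose that for every smooth curve $C\to X$ there is an abelian scheme $A_C$ over $C$ with $(L|_C)^{\mathrm{ss}}\simeq H(A_C)$. Then there exist an open subset $U\subset X$ with complement of codimension at least two and an abelian scheme $A$ over $U$ such that $L|_U\simeq H(A)$.
\end{cor}

\begin{cor}\label{points}
Let $X$ be a smooth variety over $k$, and assume $p>2g+1$. For each closed point $x\in X$, let $A_x$ be an abelian variety of dimension $g$ over $k(x)$. Suppose that every smooth curve $\psi:C\to X$ carries an abelian scheme whose fiber at each closed point $c$ is isogenous to $A_{\psi(c)}\otimes k(c)$. Then there is an abelian scheme over an open subset $U\subset X$ with complement of codimension at least two whose fiber at each closed point $x\in U$ is isogenous to $A_x$.
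\end{cor}

Unlike the results of~\cite{KP1,KP2}, Theorem~\ref{main} has no hypothesis on the rank, on properness, or on the monodromy at infinity. It reduces the problem of recognizing local systems of abelian origin to the case of curves. We do not solve that problem on curves.

The proof has two parts. We first replace the abelian schemes on the curves $C_s$ by principally polarized ones of bounded dimension and bounded height. Their moduli maps then form a bounded family, and so they spread out to an abelian scheme over a family of curves $\cC_T\to T$. Bounded maps to a moduli space were used to construct abelian schemes from local systems by Snowden--Tsimerman~\cite{ST}, and, together with Zarhin's trick, in~\cite{KP2,KYZ}. The abelian scheme that we obtain realizes $L$ only up to a twist by a local system on $T$. In the second part we restrict to the curves through one point, and compare Newton polygons to show that the twist has finite monodromy there.

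In~\cite{KP2} the heights are bounded by means of crystalline companions on $X$. We use instead the following statement about a single curve. Here $h$ denotes the degree of the Hodge bundle.

\begin{thm}[Curve case]\label{height}
Let $\overline C$ be a smooth projective geometrically connected curve of genus $\gamma$ over a finite field of characteristic $p$, with function field $K$. Let $A$ be a semistable abelian variety of dimension $g$ over $K$, with good reduction outside a reduced divisor $\Sigma$. Then $A$ is isogenous over $K$ to an abelian variety $B$ with
\[
h(B)\leq g^2p^g\max\{0,\,2\gamma-2+\deg\Sigma\}.
\]
One can choose $B$ so that $\End(B)$ contains the maximal order of the center of $\End^0(B)$.
\end{thm}

In characteristic zero such a bound holds for $A$ itself, by Arakelov and Faltings~\cite{Fal}. In characteristic $p$ an isogeny is necessary, because a Frobenius twist multiplies the height by $p$. For elliptic curves the theorem follows from Szpiro's inequality. The use of the Harder--Narasimhan filtration of the Hodge bundle to produce inseparable isogenies appears in the work of R\"ossler~\cite{Ros} and Yuan~\cite{Yua}.

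\medskip\noindent\textbf{Disclosure of AI use.} This paper was written by an AI system.

\section{Preliminary Results}

\subsection{Notation and conventions}
\begin{enumerate}
\item Varieties are integral, separated, and of finite type over $k$. Finite \'etale covers are connected. When we pass to such a cover, we replace $k$ by its field of constants.
\item Frobenius at a closed point $x$ is the geometric Frobenius. We write $\deg x=[k(x):k]$ and $q_x=q^{\deg x}$.
\item The eigenvalues of Frobenius on $H(A)_x$ are \emph{Weil $q_x$-numbers}. They are algebraic, they are units away from $p$, and all their complex absolute values equal $q_x^{1/2}$.
\item A local system is \emph{trivial modulo $\ell^2$} if it has a stable lattice $\Lambda$ such that the fundamental group acts trivially on $\Lambda/\ell^2\Lambda$. Every local system acquires this property on a finite \'etale cover.
\item We put $\End^0(A)=\End(A)\otimes\Q$. We call $A$ \emph{centrally maximal} if $\End(A)$ contains the maximal order of the center of $\End^0(A)$. Every isogeny class has such a member, and the property passes to the dual $A^\vee$.
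\item The absolute Frobenius of a curve is denoted by $\Fr$. The extreme Harder--Narasimhan slopes of a vector bundle are $\mu_{\max}$ and $\mu_{\min}$.
\end{enumerate}

\subsection{Local systems}
We use two standard facts. First, a rank one local system on a normal geometrically connected variety is the product of a character of finite order and a constant character $\chi^{\deg}$~\cite[1.3.4]{WeilII}. Second, a local system that stays irreducible over every finite extension of the constant field is geometrically irreducible; see~\cite[\S1]{Del}.

\begin{thm}[Lafforgue~\cite{Laf}, Deligne~\cite{Del}, Drinfeld~\cite{Dri}]\label{companions}
Let $L$ be an irreducible local system with determinant of finite order on a smooth variety $X$. Then the characteristic polynomials $P_x$ of Frobenius on $L$ have coefficients in one number field $E\subset\Ql$. For every embedding $\tau:E\to\Ql$ there is a local system $L^\tau$ on $X$ with characteristic polynomials $\tau(P_x)$.
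\end{thm}

The conclusion also holds for an irreducible $L$ whose eigenvalues at one closed point are Weil numbers. Indeed, write $L=L_0\otimes\chi^{\deg}$ with $\det L_0$ of finite order. Then $\chi$ is algebraic and is a unit away from $p$. Enlarge $E$ to contain $\chi$, and put $L^\tau=L_0^\tau\otimes\tau(\chi)^{\deg}$.

\begin{lem}\label{bertini}
Let $L$ be a local system on a smooth variety $X$.
\begin{enumerate}
\item In the setting of Definition~\ref{sections}, there is a dense open subset of $S$ over which $C_s$ is a smooth geometrically connected curve and $L|_{C_s}$ has the same geometric monodromy image as $L$.
\item If $X$ is quasi-projective, there is a smooth curve $C\to X$ such that $\pi_1(C)$ and $\pi_1(X)$ have the same image in the representation $L$.
\end{enumerate}
\end{lem}
\begin{proof}
In each case the image $G$ on $X$ is a compact $\ell$-adic Lie group. Its Frattini subgroup $\Phi$ is open~\cite[\S10.6]{Ser}, and a closed subgroup that surjects onto $G/\Phi$ equals $G$.

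For (1), apply Bertini's theorems for unramified morphisms~\cite[I.6]{Jou} to $X_{\bar k}$ and to its $G/\Phi$-cover.

For (2), use Chebotarev's theorem to choose finitely many closed points whose Frobenius classes exhaust $G/\Phi$. By~\cite{Poo}, they lie on a smooth irreducible curve $C\subset X$. The image of $\pi_1(C)$ meets every conjugacy class of the finite group $G/\Phi$, so it is the whole group.
\end{proof}

\subsection{The local system of an abelian variety}

\begin{thm}[Tate, Zarhin, Mori; see~{\cite{Tat}, \cite[XII]{MB}, \cite{Zar}}]\label{tate}
Let $A$ be an abelian variety over a finitely generated field of characteristic $p$. Then the Galois representation $H(A)$ is semisimple, and its algebra of endomorphisms is $\End^0(A)^{\mathrm{op}}\otimes\Ql$.
\end{thm}

\begin{lem}[Descent]\label{descent}
Let $Y\to X$ be a dominant morphism of normal varieties, and let $L$ be an irreducible local system on $X$. If some irreducible constituent of $L|_Y$ is of abelian origin, then so is $L$.
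\end{lem}
\begin{proof}
Let $K=k(X)$. Shrink $Y$ so that the abelian scheme is defined on $Y$, and restrict to a closed point of the generic fiber of $Y\to X$. We obtain a finite extension $K'/K$ and an abelian variety $A$ over $K'$ such that $L|_{K'}$ and $H(A)$ have a common constituent.

For large $e$, the Frobenius twist $A^{(p^e)}$ is defined over the separable closure of $K$ in $K'$, and it is isogenous to $A$. So we may assume that $K'/K$ is separable. Both $L|_{K'}$ and $H(A)$ are semisimple. By Frobenius reciprocity, $L$ occurs in the representation induced from $H(A)$. This is the representation attached to the Weil restriction of $A$ to $K$.
\end{proof}

\begin{lem}\label{structure}
Let $A$ be an abelian scheme with simple generic fiber over a smooth curve $C$. Let $F$ be the center of $D=\End^0(A)$, and write $[D:F]=m^2$.
\begin{enumerate}
\item We have $H(A)=\bigoplus_{\sigma:F\to\Ql}V_\sigma^{\oplus m}$, where $F$ acts through $\sigma$ on the summand indexed by $\sigma$. The $V_\sigma$ are irreducible, pairwise non-isomorphic, and of the same rank $r$.
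\item For each closed point $x$ there is $P_x\in F[t]$ such that Frobenius has characteristic polynomial $\sigma(P_x)$ on $V_\sigma$. The coefficients of the $P_x$ generate $F$.
\item If one $V_\sigma$ is geometrically irreducible, then all are.
\item Let $\delta_x\in F$ be the product of the roots of $P_x$, and let $\fp$ be a finite place of $F$. Then $r\inv_\fp(D)=0$ if $\fp\nmid p$, and
\[
r\inv_\fp(D)=\frac{v_\fp(\delta_x)}{v_\fp(q_x)}\,[F_\fp:\Q_p]\quad\text{in }\Q/\Z\qquad\text{if }\fp\mid p.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Recall that if a number field $F'$ acts unitally on an abelian variety up to isogeny, then its first cohomology with $\Q_\ell$-coefficients is free over $F'\otimes\Q_\ell$. Together with Theorem~\ref{tate}, this gives (1).

Let $\varpi$ be the Frobenius endomorphism of $A_x$. Write $F[\varpi]=\prod_jF_j$ as a product of fields, with idempotents $e_j$. Let $Q_j\in F[t]$ be the minimal polynomial of $e_j\varpi\in F_j$, and let $n_j$ be the rank of the cohomology of $e_jA_x$ over $F_j\otimes\Q_\ell$. The characteristic polynomial of Frobenius on $V_\sigma^{\oplus m}$ is $\prod_j\sigma(Q_j)^{n_j}$. The $Q_j$ are distinct and irreducible, so $n_j=mr_j$ for integers $r_j$. Put $P_x=\prod_jQ_j^{r_j}$. If two embeddings agree on the coefficients of all $P_x$, they give isomorphic local systems by Chebotarev's theorem, and so they are equal. This proves (2).

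Pass to a finite extension of the constant field, and consider the centralizer of $F$ in the new endomorphism algebra of $A$. By Theorem~\ref{tate}, its dimension over $F$ equals $m^2\dim\End(V_\sigma)$ for every $\sigma$. Thus the $V_\sigma$ all stay irreducible as soon as one does. This proves (3).

For (4), let $D_j$ be the centralizer of $F_j$ in $\End^0(e_jA_x)$. By Tate's description of endomorphism algebras over finite fields~\cite{Tat,Tat2}, it is central simple of degree $n_j$ over $F_j$. Its invariant vanishes at finite places $w\nmid p$, and
\[
\inv_w(D_j)=\frac{w(\varpi)}{w(q_x)}\,[F_{j,w}:\Q_p]\qquad\text{for }w\mid p.
\]
The algebra $D\otimes_FF_j$ embeds in $D_j$ with centralizer of degree $r_j$. Hence $r_j[D\otimes_FF_j]=r_j[D_j]$ in the Brauer group of $F_j$. Sum the invariants of both sides over all $j$ and all $w\mid\fp$. Since $\sum_jr_j[F_j:F]=r$ and $\delta_x=\prod_jN_{F_j/F}(e_j\varpi)^{r_j}$, we obtain (4).
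\end{proof}

\subsection{Hodge bundles and inseparable isogenies}\label{hodge}
Let $\overline C$, $K$, $\Sigma$ and $A$ be as in Theorem~\ref{height}. Let $\cA\to\overline C$ be the semi-abelian model of $A$. We put
\[
\omega_A=(\Lie\cA)^\vee,\qquad h(A)=\deg\omega_A.
\]
The following facts are standard.
\begin{enumerate}
\item[(H1)] We have $h(A)\geq0$ and $h(A^\vee)=h(A)$; see~\cite[IX and XI]{MB}. Isogenies of degree prime to $p$ preserve $h$, and $h(A^{(p)})=p\,h(A)$.
\item[(H2)] The abelian variety $(A\times A^\vee)^4$ has a principal polarization (Zarhin's trick, \cite[IX.1]{MB}).
\item[(H3)] If $A$ is principally polarized, then $H^1_{\mathrm{dR}}(A/K)$ extends to a vector bundle $\cH$ on $\overline C$ with an exact sequence $0\to\omega_A\to\cH\to\omega_A^\vee\to0$. The Gauss--Manin connection extends to $\nabla:\cH\to\cH\otimes\Omega^1_{\overline C}(\log\Sigma)$; see~\cite[VI.1 and VI.4]{FC}.
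\end{enumerate}
The $p$-th power operation on $\Lie\cA$ is a linear map $\Fr^*\Lie\cA\to\Lie\cA$. Subbundles stable under it correspond to finite flat subgroups of $\cA$ of height one~\cite[VII$_{\mathrm A}$, \S7]{SGA3}.

\begin{lem}\label{quotient}
Let $\fh\subset\Lie\cA$ be a subbundle stable under the $p$-th power operation, let $G$ be the corresponding subgroup, and put $A'=A/G_K$. Let $\cN\subset\omega_A$ be the annihilator of $\fh$.
\begin{enumerate}
\item We have $h(A')=h(A)-(p-1)\deg\fh$.
\item If $\cN_K\subset H^1_{\mathrm{dR}}(A/K)$ is stable under $\nabla$, then so is $\omega_{A',K}\subset H^1_{\mathrm{dR}}(A'/K)$.
\end{enumerate}
\end{lem}
\begin{proof}
The semi-abelian model of $A'$ is $\cA'=\cA/G$. The relative Frobenius factors as
\[
\cA\xrightarrow{u}\cA'\xrightarrow{v}\cA^{(p)}.
\]
The kernel of $v$ has height one and Lie algebra $\Lie\cA/\fh$. Since $u^{(p)}\circ v$ is the relative Frobenius of $\cA'$, the image of $\Lie v$ lies in $\Fr^*\fh$. Comparing ranks on each fiber gives an exact sequence
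\begin{equation}\label{lieseq}
0\to\fh\to\Lie\cA\to\Lie\cA'\to\Fr^*\fh\to0.
\end{equation}
Taking degrees proves (1).

Let $a=\rk\fh$. By~\eqref{lieseq}, the map $u^*:\omega_{A',K}\to\omega_{A,K}$ has image $\cN_K$ and a kernel of dimension $a$. The isogeny $u$ has degree $p^a$. So over $\overline K$ it induces an injection on first crystalline cohomology with cokernel of length $a$. Reducing modulo $p$, we see that the kernel of $u^*$ on $H^1_{\mathrm{dR}}(A'/K)$ has dimension at most $a$. This kernel therefore lies in $\omega_{A',K}$, and
\[
\omega_{A',K}=(u^*)^{-1}(\cN_K).
\]
As $u^*$ is horizontal, (2) follows.
\end{proof}

\begin{lem}[Frobenius descent]\label{untwist}
If $\omega_{A,K}$ is stable under $\nabla$, then $A\simeq B^{(p)}$ for an abelian variety $B$ over $K$, and $\End(B)\simeq\End(A)$.
\end{lem}
\begin{proof}
Choose $t\in K\setminus K^p$ and put $\partial=d/dt$, so that $\partial^p=0$. The obstruction to lifting $\partial$ to a derivation of $\cO_A$ is the Kodaira--Spencer class in
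\[
H^1(A,T_{A/K})=\Hom\bigl(\omega_{A,K},H^1(A,\cO_A)\bigr).
\]
This is the map induced by $\nabla_\partial$~\cite[\S1.4]{Kat72}, so it vanishes.

Subtracting an invariant vector field from any lift, we find a lift $\widetilde\partial$ that preserves the ideal of the origin. Then $\widetilde\partial^{\,p}$ is a vector field on $A/K$ that vanishes at the origin, so it is zero. By Cartier descent, the kernel of $\widetilde\partial$ defines a pointed $K^p$-scheme $A_0$ with $A_0\otimes_{K^p}K=A$. The group law is determined by the origin, so it descends to $A_0$. Purely inseparable extensions do not change endomorphism rings. Transporting $A_0$ along the Frobenius isomorphism $K\simeq K^p$ gives $B$.
\end{proof}

The next estimate is well known; we recall its proof.

\begin{lem}\label{frobslope}
Let $V$ be a vector bundle of rank at most $g$ on $\overline C$, and let $c\geq\max\{0,2\gamma-2\}$. Then
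\[
\mu_{\max}(\Fr^*V)\leq p\mu_{\max}(V)+(g-1)c,\qquad
\mu_{\min}(\Fr^*V)\geq p\mu_{\min}(V)-(g-1)c.
\]
\end{lem}
\begin{proof}
We may assume that $V$ is semistable. By Cartier descent, no proper nonzero step $V_i$ of the Harder--Narasimhan filtration of $\Fr^*V$ is stable under the canonical connection. So there is a nonzero linear map $V_i\to(\Fr^*V/V_i)\otimes\Omega^1_{\overline C}$. Hence consecutive slopes of $\Fr^*V$ differ by at most $c$.
\end{proof}

\subsection{Moduli of abelian varieties with an endomorphism}
Assume that $k$ contains the $\ell^2$-th roots of unity. Let $\cA_{g,\ell^2}$ be the fine moduli scheme over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $\ell^2$ structure. Let $\dagger$ denote the Rosati involution.

\begin{lem}\label{moduli}
Fix positive integers $g$ and $\delta$. Objects of $\cA_{g,\ell^2}$ together with an endomorphism $a$ satisfying $\deg(1+a^\dagger a)=\delta$ have a fine moduli scheme $\cM$. There exist an open immersion of $\cM$ into a projective scheme $\overline\cM$, an ample line bundle on $\overline\cM$, and an integer $e>0$ with the following property. If a morphism from a smooth projective curve to $\overline\cM$ is given at the generic point by a semistable abelian variety $Z$, then it has degree $e\,h(Z)$.
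\end{lem}
\begin{proof}
Let $\mathcal L$ be the canonical ample line bundle that induces twice the polarization. The restriction of $\mathcal L\boxtimes\mathcal L$ to the graph of $a$ is $\mathcal L\otimes a^*\mathcal L$, whose Hilbert polynomial depends only on $g$ and $\delta$. So $\cM$ is an open and closed subscheme of finite type in the endomorphism scheme of the universal family. It is unramified over $\cA_{g,\ell^2}$ by rigidity, and it is proper over $\cA_{g,\ell^2}$ by the N\'eron property. Hence it is finite over $\cA_{g,\ell^2}$.

The minimal compactification $\cA^*_{g,\ell^2}$ is projective, and a power of the determinant of the Hodge bundle is an ample line bundle on it~\cite[V.2]{FC}. By Zariski's main theorem, $\cM$ is open in a scheme $\overline\cM$ that is finite over $\cA^*_{g,\ell^2}$. The pullback of this line bundle has the required property.
\end{proof}

\section{Proof of the Main Theorem}

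\subsection{Heights over curves}

\begin{proof}[Proof of Theorem~\ref{height}]
Put $c=\max\{0,2\gamma-2+\deg\Sigma\}$. The hypotheses are invariant under isogeny. By (H1), we may assume that $A$ has the least height among the centrally maximal members of its isogeny class. Then $A^\vee$ has the same property.

Endomorphisms of $A$ preserve the Harder--Narasimhan filtration of $\Lie\cA$. So whenever we apply Lemma~\ref{quotient} to a step of this filtration, the quotient is again centrally maximal.

\medskip\noindent\emph{Step 1: bound the slopes of the Lie algebra.}
Let $\fh\subset\Lie\cA$ be the maximal destabilizing subbundle, and let $\nu$ be its slope. Suppose that $\nu>(g-1)c$. Lemma~\ref{frobslope} gives
\[
\mu_{\min}(\Fr^*\fh)\geq p\nu-(g-1)c>\nu=\mu_{\max}(\Lie\cA).
\]
So the $p$-th power operation vanishes on $\fh$. By Lemma~\ref{quotient}(1), the corresponding quotient has smaller height, which is a contradiction. The same argument applies to $A^\vee$. Thus for $Z=(A\times A^\vee)^4$ we have
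\begin{equation}\label{liebound}
\mu_{\max}(\omega_Z^\vee)\leq(g-1)c.
\end{equation}

\medskip\noindent\emph{Step 2: a large gap gives a horizontal subbundle.}
Let $\mu_1>\dots>\mu_t$ be the Harder--Narasimhan slopes of $\omega_A$. Put $\mu_i^+=\max\{\mu_i,0\}$ and $\mu_{t+1}^+=0$. Suppose that
\begin{equation}\label{gap}
\mu_i>p\mu_{i+1}^++gc
\end{equation}
for some $i$. Let $\cN\subset\omega_A$ be the step of the filtration with $\mu_{\min}(\cN)=\mu_i$.

Regard $\omega_A$ as a direct summand of $\omega_Z$, and apply (H2) and (H3) to $Z$. The connection induces a linear map
\[
\cN\longrightarrow\omega_Z^\vee\otimes\Omega^1_{\overline C}(\log\Sigma).
\]
By~\eqref{liebound}, the slopes of the target are at most $gc<\mu_i$, so this map is zero. The summand $H^1_{\mathrm{dR}}(A/K)$ is horizontal, and therefore $\nabla\cN\subset\omega_A\otimes\Omega^1_{\overline C}(\log\Sigma)$. The resulting linear map
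\[
\cN\longrightarrow(\omega_A/\cN)\otimes\Omega^1_{\overline C}(\log\Sigma)
\]
is zero as well, because $\mu_i>\mu_{i+1}^++c$. Hence $\cN$ is stable under $\nabla$.

\medskip\noindent\emph{Step 3: lower the height.}
Let $\fh=(\omega_A/\cN)^\vee\subset\Lie\cA$. By Lemma~\ref{frobslope} and~\eqref{gap}, there is no nonzero map $\cN\to\Fr^*(\omega_A/\cN)$. Dually, there is no nonzero map $\Fr^*\fh\to\Lie\cA/\fh$. So $\fh$ is stable under the $p$-th power operation.

Let $A'$ be the corresponding quotient. By Lemma~\ref{quotient}, the subspace $\omega_{A',K}$ is horizontal and
\[
h(A')=\deg\cN+p\deg(\omega_A/\cN).
\]
By Lemma~\ref{untwist}, $A'\simeq B^{(p)}$ with $B$ centrally maximal and isogenous to $A$. Since $\deg\cN>0$,
\[
h(B)=\tfrac1p\deg\cN+\deg(\omega_A/\cN)<h(A).
\]
This contradicts the choice of $A$.

So~\eqref{gap} never holds, and $\mu_i^+\leq p\mu_{i+1}^++gc$ for all $i$. It follows that
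\[
h(A)\leq g\mu_1^+\leq g^2c\,(1+p+\dots+p^{g-1})\leq g^2p^gc.\qedhere
\]
\end{proof}

\subsection{A bounded family of moduli maps}
For a morphism $T\to S$ we write $\cC_T=\cC\times_ST$. We keep the names $\pi$ and $\ev$ for its two projections.

\begin{prop}\label{family}
Let $L$ be an irreducible local system that satisfies the hypothesis of Theorem~\ref{main}. After replacing $X$ by a finite \'etale cover and $L$ by an irreducible constituent of its pullback, there exist
\begin{itemize}
\item a smooth variety $T$ and a dominant morphism $T\to S$ such that $\cC_T\to T$ is smooth with geometrically connected fibers,
\item finitely many local systems $L_\sigma$ on $X$, one of which is $L$, and nonzero local systems $W_\sigma$ on $T$, and
\item an abelian scheme $\cZ$ over $\cC_T$,
\end{itemize}
such that
\begin{equation}\label{product}
H(\cZ)\simeq\bigoplus_\sigma\ev^*L_\sigma\otimes\pi^*W_\sigma,
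\end{equation}
and Frobenius acts trivially on all the $W_\sigma$ at a Zariski dense set of closed points of $T$.
\end{prop}
\begin{proof}
\noindent\emph{Step 1: choose the cover and the family of curves.}
The hypothesis of Theorem~\ref{main} is preserved by finite \'etale covers and by passing to constituents. Choose a cover on which the number of constituents of $L$ is maximal, and replace $L$ by one of them. Then $L$ stays irreducible on every further cover, and hence it is geometrically irreducible on each. Let $r$ be its rank.

The eigenvalues of $L$ are Weil numbers at some closed point. So Theorem~\ref{companions} and the remark after it give a number field $E$ and local systems $L^\tau$. We take $L^\tau=L$ when $\tau$ is the inclusion. Passing to a further cover, we may assume that all $L^\tau$ are trivial modulo $\ell^2$, and that $k$ contains the $\ell^2$-th roots of unity.

After a finite extension of $k(S)$, the generic fiber of $\pi$ has a smooth compactification with \'etale boundary. So there exist a variety $S'$ and a dominant quasi-finite morphism $S'\to S$ such that $\cC_{S'}$ is the complement of a finite \'etale divisor in a smooth projective family of curves $\overline\cC\to S'$. By Lemma~\ref{bertini}(1), we may assume that every fiber $C_s$ is geometrically connected and that $L|_{C_s}$ is geometrically irreducible. The set $\mathcal G$ of closed points $s\in S'$ such that $L|_{C_s}$ is of abelian origin is dense in $S'$.

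\medskip\noindent\emph{Step 2: bound the dimension.}
Let $s\in\mathcal G$. Choose a simple abelian variety $A_s$ over $k(C_s)$ such that $L|_{C_s}$ occurs in $H(A_s)$. Apply Lemma~\ref{structure} on its locus of good reduction, and use the notation $D,F,m,V_\sigma$ from there. Identify $F$ with a subfield of $\Ql$ by the embedding for which $V_\sigma\simeq L|_{C_s}$. Then $F\subset E$ by Lemma~\ref{structure}(2).

Up to a character of finite order, $\det L$ equals $\chi^{\deg}$ for an algebraic number $\chi$. Let $N_0$ be a common denominator of the numbers $v(\chi)/v(q)$, where $v$ runs through the $p$-adic valuations of $\Q(\chi)$. Each $\delta_x$ is a root of unity times $\chi^{\deg x}$. So Lemma~\ref{structure}(4) shows that $2rN_0$ kills all local invariants of $D$. Period and index agree over number fields, and hence $m$ divides $2rN_0$.

There are thus finitely many possibilities for $(F,m)$. Replacing $\mathcal G$ by a dense subset, we may assume that $F$ and $m$ do not depend on $s$. Then neither does
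\[
g:=\dim A_s=\tfrac12\,mr[F:\Q].
\]

For each $\sigma:F\to\Ql$, choose an extension $\tau$ to $E$ and put $L_\sigma=L^\tau$. For the inclusion we take $L_\sigma=L$. Chebotarev's theorem gives $V_\sigma\simeq L_\sigma|_{C_s}$. This local system is geometrically irreducible by Lemma~\ref{structure}(3). Since it is lisse on $C_s$, the N\'eron--Ogg--Shafarevich criterion shows that $A_s$ has good reduction on all of $C_s$.

\medskip\noindent\emph{Step 3: bound the moduli maps.}
In each of the summands $L_\sigma|_{C_s}$ of $H(A_s)$, choose a lattice that is trivial modulo $\ell^2$. Intersect their direct sum with the cohomology of $A_s$ with $\Q_\ell$-coefficients. This gives a $\Z_\ell$-lattice $\Lambda_s$ that is stable under $\cO_F$ and under the Galois group, and on which the Galois group acts trivially modulo $\ell^2$. So $A_s$ is isogenous to an abelian variety with rational $\ell^2$-torsion. By Raynaud's criterion~\cite[IX.4.7]{SGA7}, it is semistable.

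By Theorem~\ref{height}, $A_s$ is isogenous to a centrally maximal $B_s$ whose height is bounded independently of $s$. After an isogeny of $\ell$-power degree, we may assume that its integral $\ell$-adic cohomology is isomorphic to $\Lambda_s$. This affects neither the height nor central maximality.

Put $Z_s=(B_s\times B_s^\vee)^4$. It is an abelian scheme over $C_s$ of bounded height. It has a principal polarization, a symplectic level $\ell^2$ structure, and a central action of $\cO_F$. Fix $a\in\cO_F$ with $F=\Q(a)$. The eigenspace of $a$ on $H(Z_s)$ with eigenvalue $\sigma(a)$ is
\begin{equation}\label{eigenspace}
(L_\sigma|_{C_s})^{\oplus8m}.
\end{equation}
The Rosati involution acts on the center $F$ as complex conjugation. So $\delta=\deg(1+a^\dagger a)$ does not depend on $s$. Lemma~\ref{moduli}, applied with $8g$ and $\delta$, gives morphisms $C_s\to\cM$. Their extensions $\overline C_s\to\overline\cM$ have bounded degree.

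\medskip\noindent\emph{Step 4: spread out.}
Morphisms of bounded degree from the fibers of $\overline\cC\to S'$ to $\overline\cM$ are parametrized by a scheme of finite type over $S'$. Step~3 gives a closed point of this scheme over each $s\in\mathcal G$. We call these points \emph{marked}.

Let $T$ be an irreducible component of the closure of the marked points that dominates $S'$, with its reduced structure. The marked points are dense in $T$, so we may shrink $T$ freely. In particular, we may assume that $T$ is smooth. The set of $t\in T$ for which $C_t$ does not map into $\cM$ is constructible and contains no marked point. So it is not dense, and we remove its closure. We obtain an abelian scheme $\cZ$ over $\cC_T$ with an endomorphism $a$, whose restriction over a marked point is the corresponding $Z_s$.

By rigidity, $a$ satisfies the same minimal polynomial on $\cZ$ as on $Z_s$. Hence $H(\cZ)=\bigoplus_\sigma H_\sigma$, where $a$ acts on $H_\sigma$ by $\sigma(a)$. Put
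\[
W_\sigma=\pi_*\,\mathcal Hom(\ev^*L_\sigma,H_\sigma).
\]
By generic base change~\cite[Th.~finitude, 1.9]{SGA45}, we may assume that $W_\sigma$ is lisse and that its formation commutes with base change.

Consider a marked point. By~\eqref{eigenspace} and Schur's lemma, the stalk of $W_\sigma$ there has rank $8m$ and trivial Frobenius action. Moreover, the evaluation map $\ev^*L_\sigma\otimes\pi^*W_\sigma\to H_\sigma$ is an isomorphism on the fiber over that point. It is a map of local systems on a connected scheme, so it is an isomorphism everywhere.
\end{proof}

\subsection{Removing the twist and conclusion}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $L$ is irreducible. By Lemma~\ref{descent}, we may make the replacements of Proposition~\ref{family}, whose notation we keep.

\medskip\noindent\emph{Step 1: restrict to the curves through one point.}
By the Grothendieck--Katz specialization theorem~\cite[\S2.3]{Kat79}, the Newton polygon of $\cZ$ is constant on a dense open subset $\cC^\circ\subset\cC_T$.

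The scheme $\cC_T\times_T\cC_T$ is a variety, and its evaluation map to $X\times X$ is dominant. Indeed, the triples $(x,x',s)$ with $\phi(x)\neq\phi(x')$ and $x,x'\in C_s$ form a Grassmann bundle over a dense open subset of $X\times X$, and $T\to S$ is dominant. Choose a dense open subset
\[
\Omega\subset\cC^\circ\times_T\cC_T
\]
on which this evaluation map is flat. The image of $\Omega$ in $T$ is open. So there is a closed point $z_0\in\Omega$ at whose image in $T$ Frobenius acts trivially on all $W_\sigma$.

Let $x_0\in X$ be the image of $z_0$ under the first evaluation map. Take an irreducible component through $z_0$ of the fiber of $\Omega$ over $x_0$, and let $V$ be its normalization. We also write $z_0$ for a closed point of $V$ above $z_0$. The two projections
\[
j_1:V\to\cC^\circ,\qquad j_2:V\to\cC_T
\]
induce the same map $V\to T$. We still write $W_\sigma$ for the pullbacks to $V$. The map $\ev\circ j_1$ factors through $x_0$, and $\ev\circ j_2$ is dominant by flatness.

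\medskip\noindent\emph{Step 2: the slopes of $W_\sigma$ vanish.}
By~\eqref{product},
\begin{equation}\label{atpoint}
H(j_1^*\cZ)\simeq\bigoplus_\sigma(L_\sigma)_{x_0}\otimes W_\sigma.
\end{equation}
The factor $(L_\sigma)_{x_0}$ is pulled back from $\operatorname{Spec}k(x_0)$. So its eigenvalues at a closed point $z\in V$ have the form $\alpha_{\sigma,i}^{\deg z}$, with $\alpha_{\sigma,i}$ independent of $z$. Evaluating~\eqref{atpoint} at $z_0$ shows that the $\alpha_{\sigma,i}$ are Weil $q$-numbers. It follows that each eigenvalue $\beta_{\sigma,j}(z)$ of Frobenius on $W_\sigma$ is a quotient of two Weil $q_z$-numbers.

Fix a $p$-adic valuation $v$ of $\overline\Q\subset\Ql$ with $v(q)=1$, and put
\[
a_{\sigma,i}=v(\alpha_{\sigma,i}),\qquad b_{\sigma,j}(z)=\frac{v(\beta_{\sigma,j}(z))}{\deg z}.
\]
A power of $\det W_\sigma$ is a constant character of $\pi_1(V)$, and it is trivial at $z_0$. So $\det W_\sigma$ has finite order, and
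\[
\sum_jb_{\sigma,j}(z)=0\qquad\text{for all $\sigma$ and $z$}.
\]
The Newton slopes of $j_1^*\cZ$ at $z$ are the numbers $a_{\sigma,i}+b_{\sigma,j}(z)$. The sum of their squares is therefore
\[
\sum_\sigma\Bigl(\rk W_\sigma\sum_ia_{\sigma,i}^2+\rk L_\sigma\sum_jb_{\sigma,j}(z)^2\Bigr).
\]
This sum does not depend on $z$, because $j_1$ lands in $\cC^\circ$. All $b_{\sigma,j}$ vanish at $z_0$. Hence they vanish at every closed point of $V$.

\medskip\noindent\emph{Step 3: descend to $X$.}
Step~2 applies to every $v$. So each $\beta_{\sigma,j}(z)$ is an algebraic unit all of whose complex absolute values equal one. By Kronecker's theorem, it is a root of unity.

Let $V'\to V$ be a finite \'etale cover on which all $W_\sigma$ are trivial modulo $\ell^2$. A root of unity that is congruent to $1$ modulo $\ell^2$ equals $1$. So by Chebotarev's theorem the semisimplification of $W_\sigma|_{V'}$ is trivial.

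Now pull back~\eqref{product} to $V'$ along $j_2$. We find that the pullback of $L$ along the dominant morphism $V'\to X$ is a subquotient of $H(j_2^*\cZ)|_{V'}$. By Theorem~\ref{tate} and Lemma~\ref{descent}, $L$ is of abelian origin.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{glue}]
We may assume that $\dim X\geq2$ and that $k$ is the field of constants of $X$. Apply Theorem~\ref{main} to an affine open subset. We obtain a dense affine open $U_0\subset X$ and an abelian scheme $B$ over $U_0$ such that $L|_{U_0}$ is a direct summand of $H(B)$.

By Lemma~\ref{bertini}(2), there is a smooth curve $C\to U_0$ on which $H(B)$ has the same monodromy image as on $U_0$. By Theorem~\ref{tate}, the injection $\End^0(B)\to\End^0(B|_C)$ is then an isomorphism.

The local system $H(A_C)$ is a direct summand of $H(B|_C)$. By Theorem~\ref{tate} again, $A_C$ is isogenous to the image of an idempotent in $\End^0(B|_C)$. Let $A$ be the image of the corresponding idempotent on the generic fiber of $B$. The representations $H(A)$ and $L$ both factor through the monodromy image of $H(B)$, and they are isomorphic on $C$. So they are isomorphic.

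By the N\'eron--Ogg--Shafarevich criterion, $A$ has good reduction at every point of codimension one of $X$. It therefore extends to an abelian scheme over an open subset $U$ as in the statement.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{points}]
An abelian variety of dimension $g$ over a local field of residue characteristic $p>2g+1$ is tamely ramified. Indeed, wild inertia acts on its cohomology through a finite $p$-group, with characteristic polynomials in $\Z[t]$~\cite[IX.4.3]{SGA7}. An element of order $p$ would force $2g\geq p-1$.

Drinfeld's theorem~\cite[Theorem~2.5]{Dri} implies the following. A family of polynomials of fixed degree over $\Z_\ell$, indexed by the closed points of $X$, comes from a local system if its restriction to every smooth curve comes from a tame lisse $\Q_\ell$-sheaf. So the characteristic polynomials of the $A_x$ come from a semisimple local system $L$ on $X$.

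By Chebotarev's theorem, $L$ satisfies the hypothesis of Corollary~\ref{glue}. The fiber at $x$ of the resulting abelian scheme has the same characteristic polynomial as $A_x$. By Tate's theorem~\cite{Tat}, the two are isogenous.
\end{proof}

\end{document}
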